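\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}
\newcommand{\HH}{\mathscr H}
\newcommand{\W}{\mathcal W}
\newcommand{\HS}{H_{\mathrm S}}
\newcommand{\HF}{H_{\mathrm F}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

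\title{Asymptotic completeness for the massless spin-boson model without infrared regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove asymptotic completeness for massless spin-boson models with a form factor of order $|\mathbf k|^{(\alpha-1)/2}$, for every $\alpha>-1$. The result holds for a general atom at weak coupling, and for the biased two-level atom at every nonzero coupling. The asymptotic fields form an irreducible coherent representation, which in general is not Fock.
\end{abstract}

\section{Introduction}

We study an $n$-level atom coupled to a massless scalar field. The Hamiltonian is
\[
H=\HS+\HF+\la D\,\Phi(\phi)\qquad\text{on}\quad \HH=\C^n\otimes\Gamma(L^2(\R^3)),
\]
where $\HS,D$ are hermitian matrices, $\HF=\dG(\om)$ with $\om=|\mathbf k|$, and $\hat\phi(\mathbf k)$ behaves like $|\mathbf k|^{(\alpha-1)/2}$ near the origin. De Roeck, Griesemer and Kupiainen \cite{DGK} proved asymptotic completeness for $\alpha>0$ and small $\la$, under a Fermi Golden Rule condition. We treat all $\alpha>-1$. This includes the Ohmic case $\alpha=0$ and the sub-Ohmic cases $\alpha<0$, and it is the whole range of exponents for which $H$ is bounded below.

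For $\alpha\le0$ the statement has to change. An atom with $\av D\neq0$ carries a cloud proportional to $\phi/\om\notin L^2$. One then expects no ground state in $\HH$, and infinitely many emitted photons in every state. We prove that $\HH$ nevertheless consists of free radiation only: there are functions $z_\pm$ and \emph{unitary} maps $W_\pm$ from Fock space onto $\HH$ such that the asymptotic annihilation operators satisfy
\[
W_\pm^*\,a_\pm(\mathbf k)\,W_\pm=a(\mathbf k)+z_\pm(\mathbf k).
\]
For $\alpha>0$ one can take $z_\pm=0$, which gives the theorem of \cite{DGK}. For $\alpha>-2/3$ one can take for $z_\pm$ a multiple of $\phi/\om$. For $\alpha\le-2/3$ this fails in general, and the incoming and outgoing representations are inequivalent.

The proof starts by subtracting a classical field. The remaining dynamics is generated by $L_{h(t)}$, where $L_h\ge0$ is the Hamiltonian $H+hD$ with its cloud removed, and $h(t)$ decays like a possibly very small power of $t$. We use three facts about $L_h$. At low energy, almost all the energy is carried by soft photons (Lemma~\ref{low}). An almost stationary state stores almost no energy near the atom (Proposition~\ref{relax}). Finally,
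\begin{equation}\label{key}
\|\partial_h^j\,e^{-RL_h}\|\le C_j\log^j(2+R),\qquad R>0,
\end{equation}
which allows adiabatic estimates although $L_h$ has no gap. We derive \eqref{key} from the absence of zeros of a partition function.

We then let an arbitrary state evolve and, at a geometric sequence of times, delete its distant outgoing photons. This hardly changes the probability of being a scattering state. By the three facts, it also drives the state to the ground state of $L_0$. The probability was therefore one from the start. No bound on the total photon number is used.

We close with earlier work. Completeness is known for massive bosons or with an infrared cutoff \cite{DG1,FGS}, and for perturbed harmonic atoms \cite{S}. For massless spin-boson models it was proved in \cite{DGK} and by Faupin and Sigal \cite{FS}. Both use the photon bound of \cite{DK}, which needs weak coupling and infrared regularity. Conditional results for other models are in \cite{FS,GK}. For infrared singular models, Derezi\'nski and G\'erard \cite{DG2} constructed the asymptotic fields and exhibited coherent sectors, leaving completeness open. We use their framework, and the change of representation of \cite{Ar}.

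Several tools are borrowed. The link between susceptibility and ground states is due to Hasler, Hinrichs and Siebert \cite{HHS1,HHS2}. Compactness from the pull-through formula follows \cite{G}, gaps of infrared cutoff Hamiltonians are central in \cite{BFP}, and the extension to negative frequencies comes from \cite{JP}. The separation into incoming and outgoing parts is in the spirit of \cite{E}. The appendix uses a standard polymer expansion (compare \cite{DK,Ab}) and the Ising representation of \cite{SD}.

\section{Assumptions and Results}

\subsection{Notations}

We write $\Omega$ for the vacuum, $\Phi(f)=a^*(f)+a(f)$ and $\W(f)=e^{i\Phi(f)}$. Polar coordinates identify $\h=L^2(\R^3)$ with $L^2(\R_+,d\om;\mathfrak k)$, where $\mathfrak k=L^2(S^2)$. Thus $\phi(\om)=\om\hat\phi(\om\,\cdot)$. Let $\h_\om=\operatorname{Dom}\om^{-1/2}$.

We embed $\h$ in $L^2(\R;\mathfrak k)$ and put $x=i\partial_\om$ and $x_-=\max(-x,0)$. In the representation $\check f(x)=(2\pi)^{-1/2}\int e^{i\om x}f(\om)\,d\om$, the group $e^{-it\om}$ translates to the right by $t$. For $\psi\in\operatorname{Dom}\HF^{1/2}$ put
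\[
u_\psi(\om)=\om^{1/2}a(\om)\psi\in\mathfrak k\otimes\HH,\qquad\text{so that}\quad\|u_\psi\|^2=\av{\psi,\HF\psi}.
\]
Let $g=\om^{1/2}\phi$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put $\chi_\mu=\chi(\om/\mu)$, $\bar\chi_\mu=1-\chi_\mu$ and $\Gamma_\mu=\Gamma(\one_{\om>\mu})$. Quadratic forms are extended linearly to density matrices. The letters $C$ and $c$ denote large and small positive constants.

We also need finite-mode approximations. Let $\om_k$ be the largest integer power of $1+1/k$ not exceeding $\om$. Choose finite rank projections $p_k$ on $\h$ that tend strongly to $1$, commute with $\om_k$, and project onto functions of compact support in $(0,\infty)$. If $L=K+\HF+B\Phi(\phi)$ with matrices $K,B$, let
\[
L^{(k)}=K+\dG(\om_k)+B\Phi(p_k\phi)\qquad\text{on}\quad\C^n\otimes\Gamma(\Ran p_k).
\]
For $\phi\in\h_\om$ we have $\|\om^{-1/2}(1-p_k)\phi\|\to0$, and hence
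\begin{equation}\label{modes}
\big|\av{L-L^{(k)}-\dG(\om_k(1-p_k))}\big|\le\kappa_k\av{\HF+1},\qquad\kappa_k\to0 .
\end{equation}

\subsection{Model and Assumptions}

\begin{assumption}[Form factor]\label{a1}
The function $\hat\phi$ is smooth on $\R^3\setminus\{0\}$. For some $\alpha>-1$, all multi-indices $j$ and all $N$,
\[
|\partial^j\hat\phi(\mathbf k)|\le C_{j,N}|\mathbf k|^{(\alpha-1)/2-|j|}(1+|\mathbf k|)^{-N}.
\]
If $\alpha>0$, only derivatives of order at most three are required.
\end{assumption}

\begin{assumption}[Coupling]\label{a2}
One of the following holds.
\begin{itemize}
\item[(A)] The lowest eigenvalue $e_0$ of $\HS$ is simple. For every other eigenvalue $e$, with eigenprojection $\pi_e$,
\[
\sum_{e'<e}\|\phi(e-e')\|^2\,\pi_eD\pi_{e'}D\pi_e>0\quad\text{on }\Ran\pi_e .
\]
Moreover $0<|\la|\le\la_0$, where $\la_0=\la_0(\HS,D,\phi)>0$ is sufficiently small.
\item[(B)] $\la\ne0$ is arbitrary, $\phi(\om)\neq0$ for all $\om>0$, and
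\[
\HS=\begin{pmatrix}h_0&-\Delta\\-\Delta&-h_0\end{pmatrix},\qquad D=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \Delta>0,\quad h_0\ne0 .
\]
\end{itemize}
\end{assumption}

The hypotheses of \cite{DGK} are contained in case (A) with $\alpha>0$.

The function $E(h)=\inf\spec(H+hD)$ is concave and Lipschitz. Where it is differentiable, put $m(h)=E'(h)$ and, with $J=\la^2\|\om^{-1/2}\phi\|^2$,
\begin{equation}\label{Lh}
L_h=\HS+hD+J\big(m(h)^2-2m(h)D\big)-E(h)+\HF+\la(D-m(h))\Phi(\phi).
\end{equation}
This is $H+hD-E(h)$ after the shift $a\to a-\la m(h)\phi/\om$. The shift is unitary when restricted to $\om>\mu$, and the resulting forms converge relative to $\HF+1$ as $\mu\to0$. Therefore
\begin{equation}\label{inf}
\inf\spec(L_h+\xi D)=E(h+\xi)-E(h),\qquad\xi\in\R .
\end{equation}

\subsection{Results}

For $f\in\h_\om$ the asymptotic Weyl operators
\[
\W_\pm(f)=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}\W(e^{-it\om}f)e^{-itH}
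\]
exist and satisfy the Weyl relations \cite{DG2}. Indeed, Cook's argument applies to $f\in C_c^\infty((0,\infty);\mathfrak k)$, and $f\mapsto\W(f)(\HF+1)^{-1/2}$ is norm continuous on $\h_\om$. Our main result is the following.

\begin{theorem}[Asymptotic completeness]\label{main}
Under Assumptions \ref{a1} and \ref{a2} there are functions $z_\pm$ with $\om^{1/2}z_\pm,\om z_\pm\in\h$, and unitary operators $W_\pm:\Gamma(\h)\to\HH$, such that
\begin{align}
W_\pm^*\W_\pm(f)W_\pm&=e^{2i\Re\av{f,z_\pm}}\W(f),\qquad f\in\h_\om,\label{ac1}\\
W_\pm^*HW_\pm&=E(0)+\HF+\Phi(\om z_\pm)+\|\om^{1/2}z_\pm\|^2.\label{ac2}
\end{align}
If $\alpha>0$ or $E'(0)=0$, one can take $z_\pm=0$. Then $W_\pm\Omega$ is the ground state of $H$, and $W_\pm$ are the usual wave operators.
\end{theorem}

Two representations of the form \eqref{ac1} are unitarily equivalent exactly when their functions differ by an element of $\h$; see \cite{DG2}.

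\begin{theorem}[The asymptotic representations]\label{sector}
If $\alpha>-2/3$, one can take $z_\pm=\la E'(0)\phi/\om$ in Theorem~\ref{main}. If $\alpha\le-2/3$, $\hat\phi=|\mathbf k|^{(\alpha-1)/2}$ near $0$, and $E'(0)E''(0)\neq0$, then $\W_+$ and $\W_-$ are not unitarily equivalent.
\end{theorem}

For general atoms at arbitrary coupling we obtain completeness in the shifted representation, for almost every bias.

\begin{theorem}\label{ae}
Let Assumption \ref{a1} hold, let $\la\neq0$, and let $\phi(\om)\ne0$ for all $\om>0$. Suppose that only scalars commute with both $\HS$ and $D$. Then, for almost every $h\in\R$, the space $\ker L_h$ is nonzero and finite-dimensional, and it is cyclic for both the incoming and the outgoing Weyl operators of $L_h$.
\end{theorem}

We make no claim at phase transitions. In particular, we do not treat the unbiased two-level atom with $\alpha\le0$ at strong coupling, where absence of a ground state is proved in \cite{BHKP}.

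Complex conjugation preserves the assumptions and reverses time, so we only consider $t\to+\infty$.

\section{Technical tools}

Put $s=1+\alpha$ if $\alpha<0$ and $s=0.9$ otherwise, and let
\[
\nu=\tfrac12-\tfrac s8,\qquad\theta=s+2\nu-1=\tfrac34s .
\]
Fix an integer $\ell\ge3$ with $\ell\theta>2$, taking $\ell=3$ if $\alpha>0$. Then $\|\partial_\om^j\phi(\om)\|\le C\om^{s/2-j}$ for $j\le\ell$. Fix $\gamma$ and $M$ with
\[
1/\ell<1-\gamma<\theta/2,\qquad M^\gamma=100 .
\]

\subsection{Slowly varying Hamiltonians}

Let $K,B$ be hermitian matrices. We call $L=K+\HF+B\Phi(\phi)$ \emph{stable} if $\inf\spec L=0$ and
\begin{equation}\label{stable}
\|\one_{L\le\mu}B\one_{L\le\mu}\|\le C\mu^\nu\qquad(\mu>0).
\end{equation}
Constants in estimates for stable operators depend on $L$ only through this constant and bounds on $\|K\|,\|B\|$. Write $A_\mu=\mu(L+\mu)^{-1}$. Dyadic decomposition of the spectrum gives
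\begin{equation}\label{ABA}
\|A_\mu BA_\mu\|\le C\mu^\nu,\qquad\|e^{-\tau L}B\one_{L\le\mu}\|\le C(\mu+1/\tau)^\nu .
\end{equation}

The operator $L_h$ is stable if
\begin{equation}\label{susc}
E(h+\xi)\ge E(h)+m(h)\xi-C\xi^2\qquad\text{for small real }\xi .
\end{equation}
Indeed, this bound extends to all $\xi$ because $E$ is Lipschitz. Optimizing over $\xi$ in \eqref{inf} then gives $|\av{D-m(h)}|\le C\av{L_h}^{1/2}$ for unit vectors.

Consider a family $L(t)$, $t\ge t_0$, that is stable with uniform constants, with $K(t),B(t)$ smooth and $\dot K,\dot B$ integrable. We call it \emph{slow} if, for $\mu\ge t^{-2}$ and $j=1,2$,
\begin{equation}\label{slow}
\|\partial_t^jA_\mu\|\le t^{-j-s/2}(1+\mu)^{-1/2},\qquad\|\partial_t(A_\mu BA_\mu)\|\le\mu^\nu/t .
\end{equation}
Let $U(t,t')$ be its propagator. By Gronwall's lemma, $U$ is uniformly bounded on $\operatorname{Dom}\HF^{1/2}$ and on $\operatorname{Dom}\HF$.

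In the next two lemmas $T$ is large, all times lie in $[T/M,3T]$, $\psi_t$ is a normalized solution, and $\ep$ is the value of $\ep(t)=\av{\psi_t,L(t)\psi_t}$ at any one of these times. A constant stable family is slow, and for it the restriction on times can be dropped.

\begin{lemma}[Adiabatic estimates]\label{adiab}
We have $|\ep(t)-\ep|\le CT^{-s/2}\ep+C/T$. Moreover, for $R=|t_2-t_1|$,
\begin{equation}\label{rho}
\Big\|\int_{t_1}^{t_2}U(t,\tau)B(\tau)\psi_\tau\,d\tau\Big\|\le C\varrho(R),\qquad\varrho(R):=R^{1-\nu}(1+R\ep)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\psi_t\in\operatorname{Dom}\HF$. Put $A=A_\mu$, $F=1-A$ and $X=\mu^{-1}AF^2\dot FA$. Since $LA=\mu F$, we have $LX=F^3\dot FA$ and $XL=AF^2\dot FF$. Hence
\[
\tfrac d{dt}\av{F^4}=2\Re\av{[L,X]}+O(\|\dot F\|\av{F^2}),\qquad
i\av{[L,X]}=\tfrac d{dt}\av X-\av{\dot X},
\]
where
\[
|\av X|\le\mu^{-1}\|\dot F\|\av{F^2}^{1/2},\qquad|\av{\dot X}|\le C\mu^{-1}\big(\|\dot F\|^2+\|\ddot F\|\av{F^2}^{1/2}\big).
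\]
Integrate in time and over $\mu\ge1/T$. Use \eqref{slow} and $\int_0^\infty F^2d\mu=3\int_0^\infty F^4d\mu=L$. The range $\mu<1/T$ contributes at most $1/T$ to these integrals. We obtain $|\ep(t)-\ep|\le CT^{-s/2}\sup\ep(\cdot)+C/T$, and the supremum can be absorbed.

For \eqref{rho}, let $\mu_j=2^j/R$ and $A_j=A_{\mu_j}$. Put $G_0=1$ and $G_j=1-\frac14(1+A_{j-1})^2$ for $j\ge1$. Then $A_j^2G_j=A_j^2-A_{j-1}^2$ for $j\geq1$, so $\sum_jA_j^2G_j=1$. Also $\|G_j\psi_\tau\|\le C2^{-j/2}(1+R\ep)^{1/2}$. With $X_j=\mu_j^{-1}(A_jBA_j)A_jG_j$ we have
\[
BA_j^2G_j=[L,X_j]+(A_jBA_j)G_j,\qquad\|X_j\|+T\|\dot X_j\|\le C\mu_j^{\nu-1}.
\]
After an integration by parts, the commutator contributes at most $C\mu_j^{\nu-1}$. The other term contributes at most $CR\mu_j^\nu2^{-j/2}(1+R\ep)^{1/2}$. The sum converges because $\nu<1/2$.
\end{proof}

The pull-through formula reads
\begin{equation}\label{pull}
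u_{L\psi}=(L+\om)u_\psi+g\otimes B\psi .
\end{equation}
With $u_t=u_{\psi_t}$, its integrated form is
\begin{equation}\label{duh}
U(t,t')e^{i(t'-t)\om}u_{t'}=u_t-i\int_t^{t'}e^{i(\tau-t)\om}g\otimes U(t,\tau)B(\tau)\psi_\tau\,d\tau .
\end{equation}

\begin{lemma}[Propagation bound]\label{prop}
Let either $w_t=u_t$ and $X=1+|x|$, or $w_t=\bar\chi_\mu u_t$ and $X=1/\mu+|x|$ with $\mu\le1$. If $x(t'-t)\ge0$, then
\begin{align*}
\|\check w_t(x)-U(t,t')\check w_{t'}(x+t'-t)\|&\le CX^{-(3+s)/2}\varrho\big(\min(X,|t'-t|)\big)\\&\le CX^{-1-\theta/2}(1+X\ep)^{1/2}.
\end{align*}
The left side is also at most $C\sup\|B\|\,X^{-(1+s)/2}$.
\end{lemma}

\begin{proof}
Let $f=g$ or $f=\bar\chi_\mu g$, respectively. Since $\ell>(5+s)/2$, dyadic decomposition in $\om$ gives $\|\partial_x^j\check f(x)\|\le CX^{-(3+s)/2-j}$ for $j=0,1$. In \eqref{duh} the argument of $\check f$ has modulus $|x|+|\tau-t|$. This gives the last assertion. For the first, integrate by parts in $\tau$, use \eqref{rho}, and note that $\varrho(R)\le(R/X)^{3/2}\varrho(X)$ for $R\ge X$.
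\end{proof}

\subsection{A fixed stable Hamiltonian}

For an operator $0\le b\le1$ on $\h$, let
\[
\mathsf R=\begin{pmatrix}b&-\sqrt{1-b^2}\\\sqrt{1-b^2}&b\end{pmatrix},\qquad
\Lambda_b\rho=\Tr_2\big[\Gamma(\mathsf R)(\rho\otimes|\Omega\rangle\langle\Omega|)\Gamma(\mathsf R)^*\big].
\]
Here $\Gamma(\h\oplus\h)=\Gamma(\h)\otimes\Gamma(\h)$, and $\Tr_2$ is the trace over the second factor. If $\tilde b=\om^{1/2}b\,\om^{-1/2}$ is bounded, then
\begin{equation}\label{chan}
0\le\Tr L\Lambda_b(|\psi\rangle\langle\psi|)=\av{K+B\Phi(b\phi)}+\|\tilde bu_\psi\|^2 .
\end{equation}

For constant $L$ and a unit vector $\psi$ of energy $\ep$, let $u^\pm$ be the weak limits of $e^{it(L+\om)}u_{\psi_t}$ as $t\to\pm\infty$. They exist because these vectors are bounded and, by \eqref{duh}, converge pointwise in $x$. Replacing $\psi$ by $f(L)\psi$ replaces $u^\pm$ by $f(L+\om)u^\pm$.

\begin{lemma}[Radiated energy]\label{rad}
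We have $\|u^\pm\|^2\le\ep$ and, for $R\ge1$,
\begin{equation}\label{far}
\|\one_{|x|>R}u_\psi\|^2+\|\bar\chi_{1/R}u_\psi\|^2\le C(\ep+1/R).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{chan} to $\psi_t$ with $b=1-e^{-it\om}p_ke^{it\om}$. We have $\|\tilde b-b\|\le C/k$, and $\om^{-1/2}(1-b)\phi\to0$ as $t\to\pm\infty$. Hence $\|p_ku^\pm\|^2\le\ep+C(1+\ep)/k$. Let $k\to\infty$. For \eqref{far}, use Lemma~\ref{prop} to compare with $u^+$ on $x>0$ and with $u^-$ on $x<0$.
\end{proof}

Fix $f_0\in C_c^\infty((-1,\frac14))$ with $f_0(y)=y$ on $[-\frac12,\frac18]$ and $f_0(y)\le y$ for $y\ge0$. Let $P$ be the projection onto $\ker L$.

\begin{lemma}[Low energies]\label{low}
Let $L$ be stable.
\begin{itemize}
\item[(a)] If $\mu\le1$ and $f$ is a function with $|f|\le\one_{\om\le\mu}$, then $\pm B\Phi(f\phi)\le C\mu^{\theta/2}(L+\mu)$.
\item[(b)] $P$ is nonzero and has finite rank. There is $\mu_*>0$ such that, for $\mu\le\mu_*$,
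\begin{gather}
\|\Gamma_\mu\one_{L\le\mu/8}-P\|\le C\mu^{\theta/2},\label{gs}\\
\mu f_0(L/\mu)\le\dG(\om\one_{\om\le\mu})+C\mu^{1+\theta/2}.\label{soften}
\end{gather}
\item[(c)] Suppose $P$ has rank one. Let $L'$ be stable with the same constants, with $(K',B')$ close enough to $(K,B)$. Then $\|P'-P\|\le\frac12$, and $\mu_*$ can be chosen independently of $L'$.
\end{itemize}
\end{lemma}

\begin{proof}
Recall that if $S_1Y-YS_2=Z$, with $Y,Z$ bounded and self-adjoint $S_1\ge a+d>a\ge S_2$, then $Y=\int_0^\infty e^{-\tau S_1}Ze^{\tau S_2}d\tau$. In particular $\|Y\|\le\|Z\|/d$. The same bound holds with the order of the spectra reversed.

(a) Put $\Phi=\Phi(f\phi)$, $\mu_j=2^j\mu$, $\Pi_0=\one_{L\le\mu}$ and $\Pi_j=\one_{\mu_{j-1}<L\le\mu_j}$. By \eqref{far}, $\|\Phi\Pi_j\|\le C\mu^{s/2}\mu_j^{1/2}$. For $l\ge j+3$, apply the preceding fact to \eqref{pull}, restricted to $\om\le\mu$, between $\Pi_l$ and $\Pi_j$ in both orders. This gives $\|\Pi_l\Phi\Pi_j\|\le C\mu^{1+s}\mu_l^{\nu-1}$. Inserting $\sum_l\Pi_l$ and using \eqref{stable}, we find for $j\le i$
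\[
\|\Pi_iB\Phi\Pi_j\|\le C\mu^{\theta/2}2^{-i(1/2-\nu)}(\mu_i\mu_j)^{1/2}.
\]
Since $B\Phi$ is symmetric, summation proves (a).

(b) We begin with compactness. For a unit vector $\psi\in\Ran\one_{L\le\mu/2}$ and $\om>\mu$, \eqref{pull} and \eqref{ABA} give
\begin{equation}\label{pt}
a(\om)\psi=-\phi(\om)\otimes\int_0^\infty e^{-\tau(L+\om)}Be^{\tau L}\psi\,d\tau,\qquad\|a(\om)\psi\|\le C\|\phi(\om)\|\om^{\nu-1}.
\end{equation}
Thus the expected number of photons above $\mu$ is bounded, and at most $C\mu'^\theta$ of them lie in $(\mu,\mu')$. For $\mu\le\mu'$ and a projection $p\le\one_{\om>\mu'}$,
\[
\|(\one_{\om>\mu'}-p)a(\cdot)\psi\|\le\|B\|\int_0^\infty\|(\one_{\om>\mu'}-p)e^{-\tau\om}\phi\|e^{\tau\mu'/2}d\tau .
\]
This is arbitrarily small for a suitable $p$ of finite rank. Hence, up to an arbitrarily small error, $\Gamma_\mu\psi$ lies in a fixed finite-dimensional space for all small $\mu$. The space can be chosen uniformly in $L$.

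Now let $L_j$ be uniformly stable with $(K_j,B_j)\to(K,B)$, and let $\mu_j\to0$. Suppose that unit vectors $\psi_j\in\Ran\one_{L_j\le\mu_j/2}$ converge weakly to $\psi$. Since $\av{\psi_j,L\psi_j}\to0$ and $\Gamma_{\mu_j}\to1$ strongly, compactness gives
\begin{equation}\label{cpt}
\psi\in\ker L,\qquad\|\Gamma_{\mu_j}\psi_j-\psi\|\to0 .
\end{equation}
Taking $L_j=L$ shows that $P$ has finite rank and that $\eta(\mu):=\|\Gamma_\mu\one_{0<L\le\mu/2}\|\to0$.

Assume that $\eta(\mu)\le\frac12$ and that $\kappa=\mu^{\theta/2}$ is small. Write
\[
L^0=L-B\Phi(\one_{\om\le\mu}\phi)=L^{\rm hard}+\dG(\om\one_{\om\le\mu}).
\]
The two summands act on different tensor factors. By (a), $A^0=\mu(L^0+\mu)^{-1}$ satisfies $\|A^0-A_\mu\|\le C\kappa$. It follows that
\[
\|\one_{L^0>\mu/4}\one_{L\le\mu/8}\|+\|\one_{L>\mu/2}\one_{L^0\le\mu/4}\|+\|f_0(L/\mu)-f_0(L^0/\mu)\|\le C\kappa .
\]
The projection $\Pi=\Gamma_\mu\one_{L^0\le\mu/4}$ is nonzero, and $\|(1-P)\Pi\|\le\frac12+C\kappa<1$. In particular $P\ne0$. By \eqref{pt}, $\|(1-\Gamma_\mu)P\|\le C\kappa$, so $\|(1-\Pi)P\|\le C\kappa$. When both $\|(1-P)\Pi\|$ and $\|(1-\Pi)P\|$ are less than one, they equal $\|\Pi-P\|$. Thus $\|\Pi-P\|\le C\kappa$, which gives \eqref{gs}.

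It also gives $\|(1-A^0)\Pi\|\le C\kappa$. Hence $L^{\rm hard}$ has no spectrum in $(C\kappa\mu,\mu/4]$. This proves \eqref{soften} with $L^0$ in place of $L$, and therefore \eqref{soften} itself.

(c) Applying \eqref{cpt} to ground states of $L_j$ gives $P_j\to P$. Hence $\psi=0$ in \eqref{cpt} whenever $P_j\psi_j=0$. So $\eta\le\frac12$ uniformly for small $\mu$ and $L'$ near $L$.
\end{proof}

\subsection{Dependence on the bias}

For bounded $\xi:[0,\beta]\to\C$ consider the time-ordered trace
\[
Z_{k,\beta}(\xi)=\Tr\,\mathcal T\exp\Big(-\int_0^\beta(H^{(k)}+\xi(t)D)\,dt\Big).
\]
The following lemma is proved in the appendix.

\begin{lemma}[Absence of zeros]\label{zero}
Under Assumption \ref{a2} there is $\delta>0$ such that $Z_{k,\beta}(\xi)\ne0$ for all $k$, all large $\beta$ and $\|\xi\|_\infty<\delta$. In case {\rm(A)}, $\delta$ is independent of $\la$.
\end{lemma}

The Dyson series and H\"older's inequality give $|Z_{k,\beta}(\xi)|\le e^{\beta\delta\|D\|}Z_{k,\beta}(0)$. By the Borel--Carath\'eodory inequality,
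\begin{equation}\label{BC}
\big|\log\big(Z_{k,\beta}(\xi)/Z_{k,\beta}(0)\big)\big|\le C\beta\qquad(\|\xi\|_\infty\le\delta/2).
\end{equation}
Take $\xi$ constant, and let $\beta\to\infty$ and then $k\to\infty$. By Vitali's theorem $E$ is analytic and bounded in $|h|<\delta/2$. So $L_h$ is uniformly stable for small real $h$.

The ground state of $L_0$ is simple. In case (B) this is the Perron--Frobenius theorem, since $e^{-L_0}$ is positivity improving in the Schr\"odinger representation, as in \cite{HHS2}. In case (A) it follows from Lemma~\ref{low}(c) at $\la=h=0$. That also makes all constants in Lemma~\ref{low} independent of small $\la$.

\begin{lemma}[Regularity]\label{reg}
Under Assumption \ref{a2}, \eqref{key} holds for small real $h$, and the ground state projection $P_h$ of $L_h$ is $C^1$ in $h$. If $|\partial_t^jh(t)|\le Ct^{-s-j}$ for $j\le2$, then $L_{h(t)}$ is slow for large $t_0$.
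\end{lemma}

\begin{proof}
Formula \eqref{Lh} extends analytically to small complex $h$, with $L_h^*=L_{\bar h}$. Since $\Re L_h\ge-C$, Cauchy's estimate gives \eqref{key} for $R\le1$. For $R\ge1$ consider
\[
\Tr\big(e^{-RL_h^{(k)}}e^{-RL_{h'}^{(k)}}\big)^N .
\]
This is a time-ordered trace with $\beta=2NR$ and piecewise constant $h(t)$ and $m(t)$. Integrate out the field, whose covariance $c_\beta$ is given in \eqref{cov}. The trace becomes $Z_{k,\beta}(\xi)$, with
\[
\xi=h-2Jm+\la^2c_\beta*m,
\]
times the exponential of a holomorphic function of size $O(\beta)$. Since $c_\beta\geq0$ and $\la^2\int c_\beta\to2J$ as $k\to\infty$, we have $\|\xi\|_\infty\le\delta/2$ on a fixed bidisc, for large $k$. By \eqref{BC}, $N^{-1}$ times the logarithm of the trace is holomorphic there, and bounded by $CR$ for large $N$.

Let $N\to\infty$ and then $k\to\infty$ along subsequences. By \eqref{modes}, the semigroups converge in norm once the free modes are restored, and these modes do not change the norms. We obtain a holomorphic function $\mathcal F$ with $|\mathcal F|\le CR$ and
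\[
\Re\mathcal F(h,\bar h)=2\log\|e^{-RL_h}\|,\qquad
\mathcal F(h,h')=2\log\|e^{-RL_h/2}e^{-RL_{h'}/2}\|\quad(h,h'\text{ real}).
\]
The last norm lies between $\|P_hP_{h'}\|\ge\frac12$ and $1$. So $|\mathcal F|\le C$ at real points. The two-constants theorem, applied in each variable on a smaller bidisc, gives $|\mathcal F|\le C$ when $|\Im h|,|\Im h'|\le c/\log(2+R)$. Thus $\|e^{-RL_h}\|\le C$ in this strip, and Cauchy's estimate yields \eqref{key}.

By \eqref{gs}, $\Gamma_{2^{-j}}e^{-4^jL_h}=P_h+O(2^{-j\theta/2})$. Consecutive differences of this sequence are exponentially small, and their second derivatives are $O(j^2)$. By interpolation their first derivatives are summable. So $P_h$ is $C^1$.

Laplace transformation of \eqref{key} gives $\|\partial_h^jA_\mu\|\le C_j\log^j(2+1/\mu)$. For $\mu\ge1$ and $j\geq1$ the resolvent identity gives the better bound $C_j\mu^{-1/2}$. Interpolation with \eqref{ABA} gives $\|\partial_h(A_\mu BA_\mu)\|\le C\mu^{\nu-s/4}$ for $\mu\le1$. These bounds imply \eqref{slow}.
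\end{proof}

\section{Local relaxation}

Define the energy stored within distance $R$ by
\[
\Sigma_R(\psi)=\av L-\|\one_{|x|>R}u_\psi\|^2=\av{K+B\Phi(\phi)}+\|\one_{|x|\le R}u_\psi\|^2 .
\]
In this section $L=L_0$, and it is assumed stable.

\begin{proposition}[Local relaxation]\label{relax}
Let $\delta>0$. Assume either {\rm(A)} with $|\la|\le c\delta$, or the hypotheses of Theorem~\ref{ae}, which include {\rm(B)}. For every $R$ there is $w>0$ such that
\[
\Sigma_R(\psi)\le\delta(1+\ep),\qquad\ep=\av{\psi,L\psi},
\]
for all unit vectors $\psi$ whose spectral support lies in an interval $I$ of length $w$.
\end{proposition}

\begin{proof}
Put $v=\one_{x>0}u^++\one_{x<0}u^-$ and $B(t)=e^{itL}Be^{-itL}$. By \eqref{duh},
\begin{equation}\label{uv}
(\check u_\psi-\check v)(x)=i\int_0^{\pm\infty}\check g(x+t)\otimes B(t)\psi\,dt\qquad(\pm x>0).
\end{equation}
This has norm at most $C\|B\|(1+|x|)^{-(1+s)/2}$. Since $u^\pm=\one_I(L+\om)u^\pm$, the Cauchy--Schwarz inequality in a spectral representation of $L$ gives
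\begin{equation}\label{narrow}
\|\check u^\pm(x)\|^2\le w\ep,\qquad\Big\|\int\av{f(\om),u^\pm(\om)}_{\mathfrak k}\,d\om\Big\|^2\le w\ep\|f\|_\infty^2 .
\end{equation}
Consequently
\[
\Sigma_R\le\ep-\|v\|^2+C(Rw+R^{-s/2})(1+\ep).
\]
As $\Sigma_R$ increases with $R$, it suffices to bound $\ep-\|v\|^2$ for small $w$. From \eqref{uv} we already have
\begin{equation}\label{crude}
\ep-\|v\|^2\le\av K+C\|B\|(1+\ep)^{1/2}.
\end{equation}

\emph{Case} (A). Let $\om_0>0$ be a difference of eigenvalues of $\HS$ with $\phi(\om_0)\ne0$. Let $\zeta$ be a smooth bump with $\zeta(\om_0)=1$. Choose its support inside $\{\om>0:\phi(\om)\neq0\}$ and away from all other such differences. Testing $u^+-u^-$ against $\zeta g/\|g(\cdot)\|^2$ in \eqref{narrow} gives $\|\int\check\zeta(t)B(t)\psi\,dt\|\le C(w\ep)^{1/2}$. Duhamel's formula gives
\[
\|(B(t)-e^{it\HS}Be^{-it\HS})\psi\|\le C\la^2|t|(1+\ep)^{1/2}.
\]
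For $w\le\la^4$ it follows that $\|\sum_e\pi_{e-\om_0}D\pi_e\psi\|\le C|\la|(1+\ep)^{1/2}$. The summands are orthogonal. By (A), the same bound therefore holds for $\|\pi_e\psi\|$ when $e\ne e_0$. Since $K=\HS-e_0+O(\la^2)$, the right side of \eqref{crude} is at most $C|\la|(1+\ep)$.

\emph{Arbitrary coupling.} By \eqref{crude} only bounded energies matter. Let $\psi_j$ be unit vectors whose spectral supports shrink to a point $\ep$. It suffices to show that $\ep\le\lim_j\|v_j\|^2$ along any free ultrafilter.

Take all sequences that are bounded in the graph norm of each power of $L$, or equivalently of each power of $\HF$. Give them the limit scalar product, factor out null vectors, and complete. The group $e^{it(L-\ep)}$ induces a strongly continuous group $e^{it\hat L}$, and the class $\Psi$ of $(\psi_j)$ satisfies $\hat L\Psi=0$. Matrices, $\HF$ and the operators $a^\#(f)$ act continuously on $C^\infty(\hat L)$, with their usual commutation relations. Here and below $\om^Nf\in\h$ for all $N\ge-\frac12$. We restrict to the separable subspace that these operators and the group generate from $\Psi$. Now $B(t)$ means $e^{it\hat L}Be^{-it\hat L}$.

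\emph{Step 1: products of the $B(t)$ do not lower the energy of $\Psi$.}
Let $\mathcal C_l$ be the closed span of the vectors $B(t_1)\cdots B(t_l)\Psi$. By Fatou's lemma, $a(f_1)\cdots a(f_l)\Psi$ has a kernel $\Psi_l(\om_1,\dots,\om_l)$ that is locally square integrable on $(0,\infty)^l$. It satisfies
\begin{equation}\label{hier}
\Big(\hat L+\sum_i\om_i\Big)\Psi_l=-\sum_i\phi(\om_i)\otimes B\Psi_{l-1}\big((\om_{i'})_{i'\ne i}\big).
\end{equation}
For $\tau\in\R^l$ with ordered coordinates $\tau_{(1)}\le\dots\le\tau_{(l)}$, put
\[
Y_l(\tau)=Be^{-(\tau_{(2)}-\tau_{(1)})\hat L}B\cdots e^{-(\tau_{(l)}-\tau_{(l-1)})\hat L}B\Psi .
\]
We prove by induction that $\hat L\ge0$ on $\mathcal C_l$ and that
\begin{equation}\label{wave}
\Psi_l(\om)=(-1)^l\bigotimes_i\phi(\om_i)\otimes\int_{\R_+^l}e^{-\om\cdot\tau}e^{-\tau_{(1)}\hat L}Y_l(\tau)\,d\tau .
\end{equation}
Assume this for all smaller indices. Then $Y_l$ is bounded and continuous, and the right side of \eqref{hier} equals $(-1)^l\bigotimes_i\phi(\om_i)\otimes F(\om)$, where
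\[
F(\om)=\int_{\min_i\tau_i=0}e^{-\om\cdot\tau}Y_l(\tau)\,d\tau .
\]
Represent $\hat L$ as multiplication by a function $e(\xi)$ on an $L^2$ space. For almost every $\xi$, $F(\om,\xi)$ is holomorphic in $\Re\om_i>0$. Since $\phi$ does not vanish, $F(\om,\xi)/(e(\xi)+\sum_i\om_i)$ is locally square integrable.

If $e(\xi)<0$, then $F(\cdot,\xi)$ must vanish on the simplex $\sum_i\om_i=|e(\xi)|$. By analyticity it vanishes at $\om_i=|e(\xi)|/l+iy_i$ for all real $y$ with $\sum_iy_i=0$. These values form a Fourier transform on $\{\min_i\tau_i=0\}\cong\R^l/\R(1,\dots,1)$. Hence $Y_l(\cdot,\xi)=0$ almost everywhere, and so $\one_{\hat L<0}Y_l(\tau)=0$ for all $\tau$.

The vectors $e^{-\tau_0\hat L}Y_{l-1}(\tau)$, $\tau_0\geq0$, are total in $\mathcal C_{l-1}$, where $Y_0=\Psi$. Thus $\hat L\ge0$ on $\mathcal C_l$. Solving \eqref{hier} now gives \eqref{wave}.

\emph{Step 2: neither do field polynomials with matrix coefficients.}
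Let $\mathcal N$ be the span of the vectors $B(t_1)\cdots B(t_l)\varphi$ with $l\ge0$ and $\varphi\in\Ran\one_{\hat L<0}$. Since $\hat L\ge-\ep$, we have $\mathcal N\subset C^\infty(\hat L)$. The projection $\Pi$ onto $\mathcal N^\perp$ commutes with $\hat L$ and $B$, and $\hat L\ge0$ on its range. By Step 1, every vector $a(f_1)\cdots a(f_l)\Psi$ lies in $\mathcal N^\perp$.

The operator $\mathsf b(f)=\Pi a(f)(1-\Pi)$ commutes with $B$. It also satisfies $e^{it\hat L}\mathsf b(f)e^{-it\hat L}=\mathsf b(e^{it\om}f)$, because the source term in the field equation commutes with $\Pi$. Let $f$ have compact support in $(0,\infty)$, and apply this identity to $\varphi\in\Ran\one_{\hat L<0}$. As functions of $t$, the left side has only nonnegative frequencies and the right side only strictly negative ones. So $\mathsf b(f)\varphi=0$, and by continuity this holds for all $f$. The common kernel of the $\mathsf b(f)$ is invariant under $B$ and $e^{it\hat L}$, so it contains $\mathcal N$. Hence $a^*(f)$ preserves $\mathcal N^\perp\cap C^\infty(\hat L)$.

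By normal ordering, $\Psi$ belongs to
\[
\mathcal V=\{\varphi\in C^\infty(\hat L):\ \mathsf P\varphi\in\mathcal N^\perp\text{ for all scalar field polynomials }\mathsf P\}.
\]
This space is invariant under the fields and $B$. It is invariant under $\hat L$, since $[\hat L,\mathsf P]=\mathsf P'+B\mathsf P''$ with scalar polynomials $\mathsf P',\mathsf P''$. It is therefore invariant under $K+\HF$, and under the unital $*$-algebra $\mathfrak B$ generated by the matrices $(\operatorname{ad}K)^iB$, $i\geq0$.

The derivation $\operatorname{ad}K$ of $\mathfrak B$ is inner. Thus $K=K_1+K_2$, with $K_1\in\mathfrak B$ and $K_2$ in its commutant. Then $K_2$ commutes with $B$ and $K$, so it is a scalar. Hence $\mathfrak B$ contains $K$ and $B$, and it is the full matrix algebra. We conclude that $\one_{\hat L<0}\mathsf P\Psi=0$ for every field polynomial $\mathsf P$ with matrix coefficients.

\emph{Step 3: resetting finitely many modes.}
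By \eqref{wave}, $\|\Psi_l(\om)\|\le\prod_i\|B\|\|\phi(\om_i)\|/\om_i$. The $l$-th factorial moment of $\dG(p_k)$ in $\Psi$ is thus at most $C_k^l$. The limiting distribution of $\dG(p_k)$ in $\psi_j$ is therefore a probability measure with exponential moments. Polynomials are dense in its $L^2$ space, also with polynomial weights.

Let $\varphi$ be a finite-particle unit vector in $\C^n\otimes\Gamma(\Ran p_k)$, let $(\varphi_i)$ be an orthonormal basis of such vectors, and put $X_i=|\varphi\rangle\langle\varphi_i|\otimes1$. Each $X_i$ has the form $\mathsf P\one_{\dG(p_k)=0}\mathsf P'$. Hence the class of $(X_i\psi_j)_j$ is a limit of the vectors in Step 2, and
\[
\lim_j\av{X_i\psi_j,(L-\ep)X_i\psi_j}\ge0,\qquad\sum_i\lim_j\|X_i\psi_j\|^2=1 .
\]
By \eqref{modes} we can choose $\varphi$ with $\av{\varphi,L^{(k)}\varphi}\le C\kappa_k+1/k$. Summing over $i$ and using \eqref{modes} again gives, as $k\to\infty$,
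\[
\ep\le\lim_j\av{\psi_j,\dG(\om_k(1-p_k))\psi_j}+o(1)\le\lim_j\|(\one_{\om>0}-p_k)u_{\psi_j}\|^2+o(1).
\]

Finally, $(\one_{\om>0}-p_k)(u_{\psi_j}-v_j)\to0$ as $k\to\infty$, uniformly in $j$. Indeed, by \eqref{uv} the part with $|x|>R$ is $O(R^{-s/2})$. The rest has the form $\int g_t\otimes B(t)\psi_j\,dt$, where $g_t$ is independent of $j$ and $\int\|g_t\|\,dt<\infty$, so dominated convergence applies. Thus $\ep\le\lim_j\|v_j\|^2$.
\end{proof}

\section{Proof of the main result}

\subsection{The moving frame}

If $\alpha>0$ or $m(0)=0$, put $h(t)=0$, $z(t)=-\la m(0)\phi/\om\in\h$ and $z_+=0$. In the remaining case we construct a classical path.

Let $\mathcal S^a$ be the class of smooth real functions that vanish for $t\le0$ and satisfy $|f^{(j)}(t)|\le C_j(1+t)^{-a-j}$. Define
\[
\Theta(t)=2\la^2\int_0^\infty\frac{\|\phi(\om)\|^2}{\om}\cos(\om t)\,d\om,\qquad(\mathcal Kf)(t)=\int_0^t\Theta(\tau)\dot f(t-\tau)\,d\tau .
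\]
Assumption~\ref{a1} gives $|\Theta^{(j)}(t)|\le C_j(1+t)^{-s-j}$. For $0\le a<1$, $\mathcal K$ maps $\mathcal S^a$ to $\mathcal S^{a+s}$. To see this, split the integral for $(\mathcal Kf)^{(j)}=\mathcal Kf^{(j)}$ at $t/2$, and integrate by parts $j+1$ times on $[t/2,t]$.

Extend $m$ from a neighbourhood of $0$ to a function in $C_c^\infty(\R)$. Put
\[
y_0(t)=\chi(t)m(0),\qquad y_{j+1}(t)=\chi(t)\,m\big((\mathcal Ky_j)(t)\big).
\]
Then $y_1-y_0\in\mathcal S^s$, and $y_{j+1}-y_j$ lies in the same class as $\mathcal K(y_j-y_{j-1})$. After finitely many steps, $\mathcal K(y_{j+1}-y_j)\in\mathcal S^{1+s/2}$. Set $h=\mathcal Ky_j$ and $y=y_{j+1}$. Then
\[
h\in\mathcal S^s,\qquad\mathcal Ky-h\in L^1,\qquad y(t)=m(h(t))\quad\text{for large }t .
\]
Define
\begin{equation}\label{z}
z(t)=-i\la\int_0^te^{-i(t-\tau)\om}y(\tau)\phi\,d\tau,\qquad z_\pm=\frac{\la\phi}{\om}\int_0^\infty e^{\pm i\om t}\dot y(t)\,dt .
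\end{equation}
We have $z(t)\in\h$ and $i\dot z=\om z+\la y\phi$. An integration by parts gives $2\la\Re\av{\phi,z}=\mathcal Ky-2Jy$.

Let $\mathcal D(z)=e^{a^*(z)-a(z)}$. For large $t$, the generator of $\mathcal D(z(t))^*e^{-itH}$ is therefore $L_{h(t)}+(\mathcal Ky-h)D$, up to a scalar. In the first case it is $L_0$, up to a scalar.

In both cases $L(t):=L_{h(t)}$ is slow, by Lemma~\ref{reg}. For a suitable phase $\vartheta$, the norm limit
\[
Y=\lim_{t\to\infty}e^{i\vartheta(t)}U(t_0,t)\mathcal D(z(t))^*e^{-itH}
\]
exists and is unitary. As for $H$, the limits
\[
\W^t(f)=\operatorname*{s-lim}_{t'\to\infty}U(t,t')\W(e^{-i(t'-t)\om}f)U(t',t),\qquad f\in\h_\om,
\]
exist. The Riemann--Lebesgue lemma gives $\av{e^{-it\om}f,z(t)}\to\av{f,z_+}$. Hence
\begin{equation}\label{frame}
\W_+(f)=e^{2i\Re\av{f,z_+}}\,Y^*\W^{t_0}(e^{-it_0\om}f)Y .
\end{equation}

Since $\|\partial_tP_{h(t)}\|$ is integrable, the norm limit
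\[
P_+(t)=\lim_{t'\to\infty}U(t,t')P_{h(t')}U(t',t)
\]
exists, and $\|P_+(t)-P_{h(t)}\|\to0$ as $t\to\infty$. Vectors in $\Ran P_+(t)$ have relatively compact forward orbits. Since $\W(e^{-it\om}f)\to e^{-\|f\|^2/2}$ weakly, they are vacua for $\W^t$.

Let $Q(t)$ be the projection onto the orthogonal complement of all the vectors $\W^t(f)\Psi$ with $\Psi\in\Ran P_+(t)$. Then $Q(t)=U(t,t')Q(t')U(t',t)$. We must show that $Q=0$.

\subsection{Two propositions and the conclusion}

For large $T$ put
\[
\sigma=T^{-\gamma},\qquad r=T/\log^2T,\qquad F(x)=\chi(x/r-1),\qquad q=\chi_\sigma F\chi_\sigma .
\]
The map $\Lambda^T:=\Lambda_{1-q}$ removes photons with $x\gtrsim r$ and $\om\gtrsim\sigma$. We monitor the energy, the incoming photons and the soft photons by the quadratic form
\[
G_T(\psi,t)=\av{\psi,L(t)\psi}+T^{-2}\|x_-u_\psi\|^2+\sigma^2\|\one_{\om\le\sigma}\om^{-1}u_\psi\|^2 .
\]
From now on, $o(\cdot)$ refers to $T\to\infty$ and is uniform in the state. The next two propositions are proved in Sections \ref{secrem} and \ref{secdec}.

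\begin{proposition}[Removal of outgoing photons]\label{remove}
Let $t\in[T,2T]$, let $\rho$ be a density matrix, and put $\ep=\Tr L(t)\rho$. Then
\[
\Tr L(t)\Lambda^T\rho\le\ep+CT^{-c}(1+\ep),\qquad|\Tr Q(t)(\Lambda^T\rho-\rho)|\le CT^{-c}(1+\ep).
\]
\end{proposition}

\begin{proposition}[Contraction]\label{contract}
Let $t'\in[T/M,2T/M]$, let $\rho$ be a density matrix, and put $\rho_t=U(t,t')\rho\,U(t',t)$. There is $t\in[T,2T]$ such that
\[
G_T(\Lambda^T\rho_t,t)\le\tfrac12M^{-\gamma}G_{T/M}(\rho,t')+o(\sigma).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T_1$ be large, $T_j=M^{j-1}T_1$ and $\sigma_j=T_j^{-\gamma}$. At time $t_1=T_1$ start from $\rho_1=|\psi\rangle\langle\psi|$, where $\psi$ is a unit vector with $G_{T_1}(\psi,t_1)<\infty$. Such vectors span a form core. Iterating Proposition~\ref{contract} gives times $t_j\in[T_j,2T_j]$ and states $\rho_j$. The numbers $g_j=G_{T_j}(\rho_j,t_j)/\sigma_j$ satisfy $g_j\le\frac12g_{j-1}+o(1)$, so $g_j\to0$.

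By Markov's inequality,
\[
\Tr\rho_j\one_{L(t_j)>\sigma_j/8}\le8g_j,\qquad\Tr\rho_j(1-\Gamma_{\sigma_j})\le\Tr\rho_j\dG(\one_{\om\le\sigma_j})\le g_j .
\]
Hence \eqref{gs} gives $\Tr\rho_jP_{h(t_j)}\to1$. Since $Q(t)\le1-P_+(t)$, we get $\Tr\rho_jQ(t_j)\to0$.

Time evolution preserves the expectation of $Q$. By Proposition~\ref{remove} and Gronwall's lemma, all $\rho_j$ have energy at most $C\av{\psi,(\HF+1)\psi}$. Summing the errors in Proposition~\ref{remove} gives
\[
\av{\psi,Q(T_1)\psi}\le CT_1^{-c}\av{\psi,(\HF+1)\psi}.
\]
This extends to the form domain. Evolving back to $t_0$ and letting $T_1\to\infty$, we find $Q(t_0)=0$.

Thus $\W^{t_0}$ has a cyclic vacuum vector and is the Fock representation. Now \eqref{frame} gives \eqref{ac1}. Both sides of \eqref{ac2} implement $f\mapsto e^{it\om}f$ in this irreducible representation, so they differ by a constant. They have the same infimum, so the constant is zero.
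\end{proof}

\begin{proof}[Proof of Theorem \ref{sector}]
Changing $z_\pm$ by an element of $\h$ only changes $W_\pm$ by a displacement. This settles $\alpha>0$ and $m(0)=0$. Otherwise use \eqref{z}. Since $|\dot y|\le C(1+t)^{-1-s}$,
\[
\int_0^\infty e^{\pm i\om t}\dot y\,dt=m(0)+O(\om^s).
\]
Hence $\|z_\pm(\om)-\la m(0)\phi(\om)/\om\|^2\le C\om^{3s-2}$, which is integrable at $0$ if $s>1/3$.

Under the second set of hypotheses, $\Theta'(t)\sim a\,t^{-1-s}$ with $a\neq0$. Since $h-\mathcal Ky_0\in\mathcal S^{2s}$, we get $\dot y(t)\sim aE'(0)E''(0)t^{-1-s}$. Therefore $\int\sin(\om t)\dot y\,dt\sim a'\om^s$ as $\om\to0$, with $a'\ne0$. For $s\le1/3$ this gives $z_+-z_-\notin\h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ae}]
A concave function satisfies \eqref{susc} at almost every $h$. Absorb $hD$ into $\HS$ and use the constant family $L(t)=L_0$. Lemma~\ref{low}(b) gives the claims about the dimension of the kernel. The proof that $Q=0$ applies unchanged, since for a constant family it uses neither Lemma~\ref{reg} nor simplicity of the ground state.
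\end{proof}

\section{Removal of outgoing photons}\label{secrem}

\begin{lemma}\label{loc}
Let $L$ be stable, let $\psi$ be a unit vector of energy $\ep$, and put $u=u_\psi$ and $\tilde q=\om^{1/2}q\,\om^{-1/2}$. Then $\|x_-\tilde q\|=O(T^{-\infty})$, $\one_{\om\le\sigma}\tilde q=0$, and
\begin{gather}
\Tr L\Lambda^T(|\psi\rangle\langle\psi|)\le\Sigma_{3r}(\psi)+\|\one_{x<-r}u\|^2+3\|\one_{r<x<3r}u\|^2+3\|\one_{\om\le2\sigma}u\|^2+o(\ep+\sigma),\label{after}\\
\Sigma_{3r}(\psi)\ge-T^{-c}(\ep+\sigma).\label{pos}
\end{gather}
\end{lemma}

\begin{proof}
We have $r\sigma\ge T^c$ and $r(r\sigma)^{-\ell}\le T^{-c}$. Write $\tilde q=\chi_+F\chi_-$ with $\chi_\pm=(\om/\sigma)^{\pm1/2}\chi_\sigma$. The multipliers $\chi_\pm$ and $\chi_\sigma$ have Lipschitz constant $O(1/\sigma)$, so their commutators with $F$ are $O(1/(r\sigma))$. Their kernels in $x$ decay away from the diagonal faster than any power of $\sigma|x-x'|$, and so do the derivatives of these kernels. With $e=\one_{x>r}$, it follows that
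\begin{equation}\label{psdo}
\tilde q=F\chi_\sigma^2+e\,O(T^{-c})\,e+O(T^{-\infty}).
\end{equation}
The same holds with $\chi_\sigma^2F$ or $q$ as the main term. The kernel bounds also give the estimate on $x_-\tilde q$.

Since $\|\partial_\om^\ell(\chi_\sigma\phi)\|\le C\sigma^{1/2-\ell}$, we have for $\tau\ge0$
\begin{equation}\label{tail}
\sigma^{-1/2}\av{e^{i\tau\om}\phi,q\,e^{i\tau\om}\phi}^{1/2}\le C\big(\sigma(r+\tau)\big)^{-\ell}.
\end{equation}
In particular $|\av{B\Phi(q\phi)}|\le C(1+\ep)/T$. By \eqref{psdo},
\[
(1-\tilde q)u=(1-F)u+F(1-\chi_\sigma^2)u+e\,O(T^{-c})\,eu+O(T^{-\infty})u .
\]
Up to the last term, this equals $u$ on $x\le r$. Inserting it in \eqref{chan} and using \eqref{far} gives \eqref{after}.

For \eqref{pos}, replace $F(x)$ by $F(x)+F(-x)$ and $e$ by $\one_{|x|>r}$. Then \eqref{psdo} remains valid, as does \eqref{tail} at $\tau=0$. Apply \eqref{chan} with $b=\chi_\sigma(1-F)\chi_\sigma=\chi_\sigma^2-q$. We have
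\[
\|\tilde bu\|^2\le\|(1-F)u\|^2+CT^{-c}\|\one_{|x|>r/2}u\|^2+O(T^{-\infty})\|u\|^2 .
\]
Lemma~\ref{low}(a) and \eqref{tail} give $|\av{B\Phi((1-b)\phi)}|\le CT^{-c}(\ep+\sigma)$. Together with \eqref{far}, this proves \eqref{pos}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{remove}]
The energy bound follows from \eqref{chan}, \eqref{tail} and $\|1-\tilde q\|\le1+CT^{-c}$.

Let $\mathsf R$ be the rotation associated with $b=1-q$. On $\HH\otimes\Gamma(\h)$ put
\[
V(\tau)=e^{i\tau\HF}U(t+\tau,t)\otimes1,\qquad S(\tau)=V(\tau)^*\Gamma(\mathsf R)V(\tau).
\]
The generator of $V$ is $K+B\Phi(e^{i\tau\om}\phi)$. Hence
\[
\dot S=iV^*\Gamma(\mathsf R)B\,\Phi(f_\tau)V,\qquad f_\tau=(\mathsf R^*-1)(e^{i\tau\om}\phi\oplus0).
\]
The vector $f_\tau$ is supported in $\om\ge\sigma$, and $\|f_\tau\|^2=2\av{e^{i\tau\om}\phi,q\,e^{i\tau\om}\phi}$. By \eqref{tail}, $S(\tau)$ converges strongly to an isometry $S$, with
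\begin{equation}\label{close}
\|(S-\Gamma(\mathsf R))\psi\otimes\Omega\|\le CT^{-c}\|(\HF+1)^{1/2}\psi\| .
\end{equation}

Put $\W^{\rm ex}(f_1\oplus f_2)=\W^t(f_1)\otimes\W(f_2)$. Both $\mathsf R$ and $\mathsf R^*$ preserve $\h_\om\oplus\h_\om$, and $S\W^{\rm ex}(f)=\W^{\rm ex}(\mathsf Rf)S$. Moreover $S$ fixes $\Psi\otimes\Omega$ for $\Psi\in\Ran P_+(t)$, because the orbit of $\Psi$ is relatively compact and $q\,e^{i\tau\om}\to0$ strongly. So $S$ maps $\ker Q(t)\otimes\Gamma(\h)$ onto itself. Being an isometry, it commutes with $Q(t)\otimes1$. Now \eqref{close} proves the claim.
\end{proof}

\section{Decay of the local energy}\label{secdec}

In this section a bar denotes the average over $t\in[T,2T]$, and $\psi_t$ and $\ep$ are as in Lemma~\ref{adiab}.

Let $w_t$ be as in Lemma~\ref{prop}, and let $X_R\le CT$ be the value of $X$ at $|x|=R$. Apply that lemma with $t'=3T$ for $x>0$ and $t'=T/2$ for $x<0$. Then $|x+t'-t|\ge T/2$, so \eqref{far} applies at time $t'$. Integrating first in $t$, we get
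\begin{equation}\label{ann}
\overline{\|\one_{R\le|x|\le4r}w_t\|^2}\le C\big(r/T+X_R^{-\theta}\big)(\ep+1/X_R).
\end{equation}
In the same way, the last assertion of Lemma~\ref{prop} gives
\begin{equation}\label{ann2}
\overline{\|\one_{|x|\le3r}u_t\|^2}\le C+C\ep\,r/T .
\end{equation}

\begin{lemma}\label{decay}
We have $\overline{\Sigma_{3r}(\psi_t)}\le10^{-3}\ep+o(\ep+\sigma)$, where $\Sigma_{3r}$ refers to $L(t)$.
\end{lemma}

\begin{proof}
By \eqref{pos}, the time average $\mathcal Q$ of $\Sigma_{3r}+T^{-c}(L(t)+\sigma)$ is a nonnegative quadratic form in $\psi_T$. Decompose $\psi_T$ according to the spectrum of $L(T)$. The blocks are a lowest block of energy at most $T^{-(1+\gamma)/2}$, then $O(\log T)$ dyadic blocks $(\mu/16,\mu/8]$ with $\mu\le\mu_1$, a middle block $(\mu_1/8,E_1]$, and a high block $(E_1,\infty)$. We estimate $\overline{\Sigma_{3r}}$ for a unit vector in each block.

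\emph{Lowest block.} By Lemma~\ref{adiab}, $\Sigma_{3r}\le\ep(t)=o(\sigma)$.

\emph{Dyadic blocks.} The operator $f_0(L(t)/\mu)$ is a smooth function of $A_\mu$. By \eqref{slow}, its expectation changes by at most $CT^{-s/2}$. At time $T$ this expectation is $\ep/\mu$. Lemma~\ref{adiab} and \eqref{soften} therefore give
\[
\ep(t)\le\|\bar\chi_\mu u_t\|^2+C(\mu^{\theta/2}+T^{-c})\mu .
\]
Since $\mu r\ge T^c$,
\[
\|\bar\chi_\mu u_t\|^2\le\|\one_{|x|\le4r}\bar\chi_\mu u_t\|^2+\|\one_{|x|>3r}u_t\|^2+O(T^{-\infty}).
\]
By \eqref{ann} with $R=0$, we obtain $\overline{\Sigma_{3r}}\le C(\mu^{\theta/2}+\log^{-2}T)\ep$. The sum of these coefficients over the dyadic blocks is at most $C\mu_1^{\theta/2}+o(1)$.

\emph{High block.} By \eqref{ann2}, $\overline{\Sigma_{3r}}\le(CE_1^{-1/2}+o(1))\ep$.

Fix $\mu_1\le\mu_*$ and $E_1$ so that $C\mu_1^{\theta/2}+CE_1^{-1/2}\le10^{-4}$. In case (A) these choices are independent of $\la$.

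\emph{Middle block.} Let $\delta>0$. By \eqref{ann}, we can fix $R$ such that $\overline{\Sigma_{3r}}\le\overline{\Sigma_R}+\delta+o(1)$. In $\Sigma_R$ we may replace $L(t)$ by $L_0$, with an error $o(1)$.

The state $\bar\rho=\overline{|\psi_t\rangle\langle\psi_t|}$ has a uniformly bounded second moment of $L_0$. Since $h(t)\to0$, for each fixed $\tau$ we have
\[
\|e^{-i\tau L_0}\bar\rho\,e^{i\tau L_0}-\bar\rho\|_1=o(1).
\]
Take $w$ from Proposition~\ref{relax}, and a real $\zeta\in C_c^\infty((0,w))$ with $\|\zeta\|_2=1$. Up to $o(1)$ in trace norm, $\bar\rho$ equals
\[
\int|\check\zeta(\tau)|^2e^{-i\tau L_0}\bar\rho\,e^{i\tau L_0}d\tau=\int\zeta(L_0-e)\,\bar\rho\,\zeta(L_0-e)\,de .
\]
By the second moment bound, the expectations of $\Sigma_R$ also agree up to $o(1)$. The last state is a mixture of vectors to which Proposition~\ref{relax} applies. Hence $\overline{\Sigma_{3r}}\le2\delta(1+\ep)+o(1)$. For $\delta$ small in terms of $\mu_1$, this is at most $(10^{-4}+o(1))\ep$. In case (A), this choice determines $\la_0$.

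The triangle inequality for $\mathcal Q^{1/2}$ and the Cauchy--Schwarz inequality now give, for a general unit vector,
\[
\mathcal Q^{1/2}\le(2\cdot10^{-4}+o(1))^{1/2}\ep(T)^{1/2}+o(\sigma^{1/2}).
\]
Together with Lemma~\ref{adiab}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contract}]
We bound the time average of $G_T(\Lambda^T\rho_t,t)$. By linearity it suffices to consider pure states. Let $\ep=\ep(t')$ and
\[
\mathcal I=T^{-2}\|x_-u_{t'}\|^2,\qquad\mathcal J=\sigma^2\|\one_{\om\le2\sigma}\om^{-1}u_{t'}\|^2 .
\]
Then $\mathcal I+\mathcal J\le M^{-2\gamma}G_{T/M}(\rho,t')$.

\emph{Incoming photons.} For $x<0$, Lemma~\ref{prop} compares $\check u_t(x)$ with $\check u_{t'}(x+t'-t)$, where $t-t'\ge T/2$. The squared error integrates to at most $Cr^{-\theta}(\ep+1/r)$ over $x<-r$. With the weight $x^2$, it integrates to at most $CT^{2-\theta}(\ep+1/T)$ over $x<0$. Hence
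\[
\|\one_{x<-r}u_t\|^2\le8\mathcal I+o(\ep+\sigma),\qquad T^{-2}\|x_-u_t\|^2\le2\mathcal I+o(\ep+\sigma).
\]

\emph{Soft photons.} Write the integral in \eqref{duh} as $g(\om)\otimes\mathcal Z(\om)$. Up to a phase, $\mathcal Z$ is the Fourier transform of $\one_{[t',t]}(\tau)U(t,\tau)B(\tau)\psi_\tau$. Average this function over sliding intervals of length $1/\mu$. Plancherel's theorem and \eqref{rho} give
\[
\int_0^\mu\|\mathcal Z(\om)\|^2d\om\le C(T+1/\mu)\,\mu^2\varrho\big(\min(T,1/\mu)\big)^2 .
\]
We have $\|\om^{-1}g(\om)\|^2\le C\om^{s-1}$. Summing over dyadic $\mu\le2\sigma$ yields
\[
\|\one_{\om\le2\sigma}\om^{-1}g\otimes\mathcal Z\|^2\le CT^{2-\theta}(\ep+\sigma).
\]
Our choice of $\gamma$ gives $\sigma^2T^{2-\theta}\to0$. Therefore
\[
\sigma^2\|\one_{\om\le2\sigma}\om^{-1}u_t\|^2\le2\mathcal J+o(\ep+\sigma),\qquad\|\one_{\om\le2\sigma}u_t\|^2\le8\mathcal J+o(\ep+\sigma).
\]

\emph{Conclusion.} In the last two terms of $G_T$, the map $\Lambda^T$ replaces $u_t$ by $(1-\tilde q)u_t$. By Lemma~\ref{loc}, these terms then total at most $3\mathcal I+2\mathcal J+o(\ep+\sigma)$. For the energy we use \eqref{after}, Lemma~\ref{decay}, and \eqref{ann} with $R=r$. Altogether,
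\[
\overline{G_T(\Lambda^T\rho_t,t)}\le10^{-3}\ep+26(\mathcal I+\mathcal J)+o(\ep+\sigma)\le\tfrac1{200}G_{T/M}(\rho,t')+o(\sigma).
\]
For some $t\in[T,2T]$ the value is at most the average.
\end{proof}

\appendix
\section{Absence of zeros}

Here we prove Lemma~\ref{zero}. Let $Z$ be $Z_{k,\beta}(\xi)$ divided by the free partition function of the retained modes. The thermal covariance of $\Phi(p_k\phi)$ is
\begin{equation}\label{cov}
c_\beta(t)=\Big\langle p_k\phi,\frac{e^{-t\om_k}+e^{-(\beta-t)\om_k}}{1-e^{-\beta\om_k}}\,p_k\phi\Big\rangle,\qquad\int_0^\beta c_\beta=2\|\om_k^{-1/2}p_k\phi\|^2\le C,
\end{equation}
for $0\le t\le\beta$, extended periodically. It is nonnegative. By Wick's theorem,
\[
Z=\Tr_{\C^n}\mathcal T\exp\Big(-\int(\HS+\xi D)\,dt+\frac{\la^2}2\iint c_\beta(t-t')D_tD_{t'}\,dt\,dt'\Big),
\]
where the subscripts indicate time ordering.

\subsubsection*{Case (B)}
The Trotter approximants of $Z$ are partition functions of ferromagnetic Ising models. If $\|\xi\|_\infty<|h_0|$, the real parts of all external fields are nonzero and have the same sign. By the Lee--Yang theorem \cite{LY}, such partition functions do not vanish. Hurwitz's theorem, applied to $w\mapsto Z(w\xi)$, together with $Z(0)>0$, gives $Z(\xi)\ne0$.

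\subsubsection*{Case (A)}
We may assume $e_0=0$. Fix a small $\eta>0$. Divide the time circle into blocks with lengths in $[\tau_0,2\tau_0]$. Choose first $\tau_0$ large and then $\delta$ small, so that $e^{2\tau_0\delta\|D\|}\le2$ and the propagator of $\HS+\xi D$ across any block is $\pi_{e_0}+R$ with $\|R\|\le\eta$.

Expand the double integral into lines joining pairs of times. In each block containing no endpoint of a line, expand $\pi_{e_0}+R$ into its two terms. Call a block inactive if it carries $\pi_{e_0}$, and active otherwise. Polymers are the components of the set of active blocks, where two blocks are joined if they are neighbours or share a line.

Since $\pi_{e_0}$ has rank one, the trace factorizes over polymers. If no block is inactive there is a single polymer, and the trace costs a factor $n$. Thus $Z$ is the partition function of polymers $X$ with weights $\mathsf w(X)$. Two polymers are incompatible when they overlap or are adjacent.

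For an unordered pair $e$ of blocks, possibly equal, put
\[
y_e=\eta^{-2}\Big(\exp\Big(\la^2\|D\|^2\iint_ec_\beta\Big)-1\Big).
\]
By \eqref{cov}, for small $\la$ we have $\sum_{e\ni i}y_e\le1$ for every block $i$. If $G$ is the set of pairs joined by lines, at least $|X|-2|G|$ blocks of $X$ carry $R$. Hence
\[
|\mathsf w(X)|\le n(2\eta)^{|X|}\sum_G\prod_{e\in G}y_e\le n(2\mathrm e\eta)^{|X|}\sum_{\text{trees on }X}\ \prod_e\big(y_e+\one_{e\text{ joins neighbours}}\big).
\]
In the second step we selected a spanning tree and summed freely over the other edges. By Cayley's formula, the tree sum over all $X\ni i$ with $|X|=j$ is at most $3^{j-1}j^{j-2}/(j-1)!\le(3\mathrm e)^j$. For small $\eta$, therefore,
\[
\sum_{X\ni i}|\mathsf w(X)|\,\mathrm e^{|X|}\le n\sum_{j\ge1}(6\mathrm e^3\eta)^j\le\tfrac13 .
\]
So for every $X$, the sum of $|\mathsf w(X')|\mathrm e^{|X'|}$ over the polymers $X'$ incompatible with $X$ is at most $|X|$. This is the criterion of Koteck\'y and Preiss \cite{KP}, and it implies $Z\ne0$. \qed

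\end{document}
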